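\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\Large Linear Boltzmann equation for waves in stationary random fields without mixing rates}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\textbf{Abstract.} We prove that a quantum particle weakly coupled to a stationary random field is governed, for all kinetic times, by the linear Boltzmann equation whose collision kernel is the spectral density of the field. In dimension $d\geq3$ this holds for every bounded centered function of an i.i.d. field which has a bounded spectral density. No mixing rate and no bound on the higher order correlations is required. In dimension two we add a condition at frequency zero. The convergence is in mean square with respect to the medium and the initial momentum. The result is a multiple scattering counterpart of the central limit theorem for the Fourier transform of a random field. The proof does not expand the evolution in a perturbation series. It combines a dispersion relation, valid for ergodic potentials, with a noncommutative central limit theorem and a dyadic argument. The examples include fields with nonsummable cumulants and fields of zero entropy.

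\section{Introduction}

Let $V$ be a centered stationary random field on $R^{d}$ with spectral density $f$. Its Fourier transform over a large box,
\[
\int_{[0,n]^{d}}\ee^{-\ii\xi\cdot x}V(x)\,dx,
\]
is the amplitude with which a plane wave, scattered once by this part of the medium, changes its momentum by $\xi$. The periodogram is the corresponding intensity. Peligrad and Wu (2010) for sequences, and Peligrad and Zhang (2019) for lattice fields, showed that the normalized transform is asymptotically Gaussian at almost all frequencies, with variance proportional to $f$; see also Cohen and Conze (2013). Their assumptions are qualitative. Once a null set of frequencies is discarded, the spectral density determines the limit and the speed of mixing plays no role.

In this paper we ask whether the same principle holds when the wave is scattered many times. Consider the operator
\[
H=H_{0}+\eps V(x),\qquad H_{0}=\tfrac12|\pp|^{2},\qquad \pp=-\ii\nabla,
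\]
on the kinetic time scale $\eps^{-2}$. The Fourier transform is now replaced by the time ordered exponential
\begin{equation}
U_{t}=\ee^{\ii tH_{0}/\eps^{2}}\ee^{-\ii tH/\eps^{2}},\qquad
\frac{d}{dt}U_{t}=-\frac{\ii}{\eps}V(x+t\pp/\eps^{2})U_{t}. \label{U}
\end{equation}
Kinetic theory predicts that, as $\eps\to0$, the phase space density of the wave solves the linear Boltzmann equation
\begin{equation}
\partial_{t}F+k\cdot\nabla_{x}F=2\pi\int f(k'-k)\,\delta\Big(\frac{|k'|^{2}-|k|^{2}}{2}\Big)\big(F(k')-F(k)\big)\,dk'. \label{Boltz}
\end{equation}
The medium enters (\ref{Boltz}) only through $f$, although $U_t$ involves its correlations of all orders.

Equation (\ref{Boltz}) was derived for Gaussian fields by Spohn (1977) for small $t$, and by Erd\H{o}s and Yau (2000) for all $t$. Lattice models with independent variables were treated by Chen (2006), Lukkarinen and Spohn (2007) and Butz (2015). Longer time scales were reached by Erd\H{o}s et al. (2008), Hern\'{a}ndez (2024) and Black et al. (2025). The decay of the unscattered wave, known as Fermi's golden rule, was studied by Chen et al. (2018) and Duerinckx and Shirley (2021). To our knowledge, all the derivations for a static random medium use Gaussianity, independence, or quantitative information on correlations of high order.

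Our main result, Theorem \ref{main}, needs no such information. We assume that $V$ and $f$ are bounded and that $V$ can be approximated in $L_{2}$, at no specified rate, by fields with summable cumulants. Every centered function of an i.i.d. field has this approximation property. For $d\geq3$ we obtain the golden rule and equation (\ref{Boltz}) for all $t$, and we show that the limit is self-averaging. For $d=2$ we also assume that $f(\xi)/|\xi|^{2}$ is integrable. As in the theorems on the Fourier transform, we give up the statement for an individual frequency: the convergence is in the mean over the initial momentum.

For a linear statistic, an approximation of the field in $L_{2}$ is enough by Parseval's identity. For $U_{t}$ it is not, because Duhamel's formula multiplies the error by $1/\eps$. We therefore approximate only the test operators. The proof has three parts.

First, the averaged amplitude of the unscattered wave has an analytic continuation in $1/|k|$. This gives its weak limit and a sharp a priori bound. Analyticity of the forward amplitude goes back to Khuri (1957). Potentials in divergence form and operator pencils were used in spectral theory by Denisov (2004, 2008) and Safronov (2011).

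Second, the linear term of (\ref{U}) converges to an operator valued semicircular system, in the sense of Shlyakhtenko (1999). Limits of this type were found by Accardi and Lu (1996) and Accardi et al. (1998).

Third, we identify the limit of $U_{t}$ from these two facts and the finite speed of the wave. Here we split time dyadically, as in the theory of rough paths (Lyons, 1998), and compare norms.

Section 2 contains the definitions. In Section 3 we prove the averaged golden rule, and then state and prove the main theorem. Section 4 gives examples. Four auxiliary lemmas are proved in Section 5.

\section{Preliminaries}

\textbf{Stationary potentials and spectral density}

\bigskip

Let $d\geq2$ and let $(T^{\mathbf{n}})_{\mathbf{n}\in Z^{d}}$ be an ergodic measure preserving action on a standard probability space $\Omega_{0}$. We randomize the origin of the lattice in the usual way. The space $\Omega=[0,1)^{d}\times\Omega_{0}$ carries the ergodic action of $R^d$ given by
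\[
T_{x}(y,\omega)=(x+y-[x+y],T^{[x+y]}\omega).
\]
We identify a variable $Z$ on $\Omega$ with the stationary field $Z(x)=Z\circ T_{x}$. The norm of $L_{2}(\Omega)$ is denoted by $\|\cdot\|$, and inner products are linear in the second argument. Let $D$ be the selfadjoint generator, $Z\circ T_{x}=\ee^{\ii x\cdot D}Z$. If $Z$ has a spectral density $f_{Z}$, then $\|m(D)Z\|^{2}=\int|m|^{2}f_{Z}\,d\xi$.

Throughout, $V$ is real, bounded and centered, and has a spectral density $f$ such that
\begin{equation}
\int f(\xi)|\xi|^{-2}d\xi<\infty. \label{IR}
\end{equation}
If $d\geq3$ and $f$ is bounded, (\ref{IR}) holds automatically. Our only condition on the dependence is the following.

\medskip

\textbf{(A)} There is a linear space $\mathcal{C}$ of bounded centered real variables on $\Omega_{0}$ such that, for all $r\geq1$ and $Y_{0},\dots,Y_{r}\in\mathcal{C}$,
\[
\sum_{\mathbf{n}_{1},\dots,\mathbf{n}_{r}}|\mathrm{cum}(Y_{0},Y_{1}\circ T^{\mathbf{n}_{1}},\dots,Y_{r}\circ T^{\mathbf{n}_{r}})|<\infty,
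\]
and $V(y,\cdot)$ belongs to the closure of $\mathcal{C}$ in $L_{2}(\Omega_0)$ for almost all $y$.

\medskip

Nothing is assumed about the cumulants of $V$ itself. We call $Z$ \textit{elementary} if
\begin{equation}
Z(y,\omega)=\sum_{i=1}^{r}\sum_{\mathbf{n}}v_{i}(y-\mathbf{n})Y_{i}(T^{\mathbf{n}}\omega), \label{elem}
\end{equation}
where $Y_{i}\in\mathcal{C}$, the $v_{i}$ are real, and $\hat{v}_{i}\in C_{c}^{\infty}(R^{d}\setminus\{0\})$.

\bigskip

\textbf{The collision kernel}

\bigskip

Define the kernel $\sigma$ and the total rate $\Gamma(k)=\sigma(k,R^{d})$ by
\[
\int\phi(k')\sigma(k,dk')=2\pi|k|^{d-2}\int_{|\theta|=1}\phi(|k|\theta)f(|k|\theta-k)\,d\theta.
\]
The measure $dk\,\sigma(k,dk')$ is symmetric. When $f$ is bounded, let $(K_{t})$ be the Markov jump process with rates $\sigma$, and let $E_{k}$ be its expectation for $K_{0}=k$. The law of $(x+\int_{0}^{t}K_{s}ds,K_{t})$ solves (\ref{Boltz}).

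For a unit vector $\theta$ and $\im z<0$ put
\[
\Phi_{\theta}(z)=-\ii z^{2}\int\frac{f(\xi)\,d\xi}{\theta\cdot\xi+z|\xi|^{2}/2}=-\ii z^{2}\int\frac{\nu_{\theta}(dx)}{z-x}.
\]
Here $\nu_{\theta}$ is the image of the finite measure $2f(\xi)|\xi|^{-2}d\xi$ under $\xi\mapsto-2\theta\cdot\xi/|\xi|^{2}$. By the coarea formula its density at $1/r$ is $r\Gamma(r\theta)/2\pi$. The theorem on boundary values of Cauchy integrals shows that, for almost all $k=r\theta$, the limit
\[
\Sigma(k)=r\,\Phi_{\theta}(1/r-\ii0)
\]
exists and $2\re\Sigma(k)=\Gamma(k)$.

\bigskip

\textbf{Covariant operators}

\bigskip

Let $\mathcal{M}$ be the von Neumann algebra of bounded random operators on $L_{2}(R^{d})$ for which shifting the sample by $T_x$ amounts to conjugating by the translation by $x$. It contains the bounded stationary fields, acting by multiplication, and the bounded functions of $\pp$ and of $H$. It has the normal semifinite trace
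\[
\tau(A)=(2\pi)^{d}E\operatorname{Tr}(1_{[0,1)^{d}}A1_{[0,1)^{d}});
\]
see Lenz et al. (2007). We write $\|A\|_{r}=\tau(|A|^{r})^{1/r}$ and use H\"{o}lder's inequality for these norms (Pisier and Xu, 2003).

An operator with $\|A\|_{2}<\infty$ has a \textit{symbol} $k\mapsto A_{k}\in L_{2}(\Omega)$, with
\[
(Aa)(x)=(2\pi)^{-d}\int\ee^{\ii k\cdot x}A_{k}(x)\hat{a}(k)\,dk,\qquad\|A\|_{2}^{2}=\int\|A_{k}\|^{2}dk.
\]
The symbols of $A\phi(\pp)$, $\phi(\pp)A$ and $VA$ are $\phi(k)A_{k}$, $\phi(k+D)A_{k}$ and $VA_{k}$. This is the fibration used by Duerinckx and Shirley (2021). We often write $\phi$ for $\phi(\pp)$. The automorphisms
\[
\alpha_{s}(A)=\ee^{\ii sH_{0}/\eps^{2}}A\ee^{-\ii sH_{0}/\eps^{2}},\qquad
\beta_{\kappa}(A)=\ee^{-\ii\eps^{2}\kappa\cdot x}A\ee^{\ii\eps^{2}\kappa\cdot x}
\]
preserve $\tau$. The symbol of $\beta_{\kappa}A$ is $A_{k+\eps^{2}\kappa}$, and $U_{s+t}=\alpha_{s}(U_{t})U_{s}$.

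Fix a shell $S=\{r_{1}\leq|k|\leq r_{2}\}$ with $r_{1}>0$, and put $q=1_{S}(\pp)$. Constants $C$ may depend on $V$ and $S$, but not on $\eps\in(0,1]$. Let
\[
\Lambda_{k}(\xi)=k\cdot\xi+\tfrac12|\xi|^{2},\qquad
\psi_{t}(k)=\exp\big(-\ii t\eps^{-2}(\Lambda_{k}(D)+\eps V)\big)1.
\]
On $S$, the symbol of $U_{-t}^{\ast}q$ is $\psi_{t}(k)$, and that of $U_{t}q$ is $\ee^{\ii t\Lambda_{k}(D)/\eps^{2}}\psi_{t}(k)$. In particular $\tau(U_{t}\phi q)=\int_{S}\phi\,E\psi_{t}\,dk$. Since $\|(\Lambda_k(D)+\eps V)\psi_t\|$ does not depend on $t$,
\begin{equation}
\|\Lambda_{k}(D)\psi_{t}(k)\|\leq C\eps. \label{energy}
\end{equation}

\section{Results and proofs}

\textbf{The golden rule on average}

\bigskip

Our first theorem uses neither condition (A) nor the boundedness of $f$.

\begin{theorem}
\label{golden}Let $V$ be a bounded centered ergodic field satisfying (\ref{IR}). Then, for all real $t$,
\begin{equation}
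\int_{S}\|\psi_{t}(k)-1\|^{2}dk\leq C|t|. \label{apriori}
\end{equation}
Moreover, for $t\geq0$ and bounded measurable $\phi$,
\begin{equation}
\lim_{\eps\to0}\int_{S}\phi(k)E\psi_{t}(k)\,dk=\int_{S}\phi(k)\ee^{-t\Sigma(k)}dk. \label{weak}
\end{equation}
\end{theorem}

\textbf{Proof of Theorem \ref{golden}.} We first make the operator positive. Put $\varphi=(\eps^{2}+|D|^{2})^{-1}V$. The kernel of $(\eps^2-\Delta)^{-1}$ and its gradient have $L_{1}$ norms $\eps^{-2}$ and $C\eps^{-1}$. So $|\varphi|\leq C\eps^{-2}$ and $|D\varphi|\leq C\eps^{-1}$. For $1\leq M\leq\eps^{-2}$ let
\[
W=\max(M,\,8|D\varphi|^{2}+2\eps|\varphi|).
\]
Then $\eps^{2}W\leq C$, with $C$ independent of $M$. By (\ref{IR}), as $\eps\to0$, $D\varphi$ converges in $L_{2}$ and $\|\eps\varphi\|\to0$. Hence $W^{1/2}$ converges in $L_{2}$, and $w=\lim EW$ satisfies $w-M\to0$ as $M\to\infty$.

Since $V=|D|^{2}\varphi+\eps^{2}\varphi$, integration by parts gives
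\begin{align*}
\eps|\langle\psi,V\psi\rangle|&\leq2\eps\|D\psi\|\,\|\psi D\varphi\|+\eps^{3}\langle\psi,|\varphi|\psi\rangle\\
&\leq\tfrac14\|D\psi\|^{2}+\tfrac12\eps^{2}\langle\psi,W\psi\rangle.
\end{align*}
Therefore
\begin{equation}
L:=\tfrac12|D|^{2}+\eps V+\eps^{2}W\geq\tfrac14|D|^{2}+\tfrac12\eps^{2}W. \label{pos}
\end{equation}
Let $\tilde{\psi}_{t}(k)=\exp(-\ii t\eps^{-2}(k\cdot D+L))1$. Lemma \ref{compare} in Section 5, applied to $\eps V+\eps^{2}M$ and $\eps V+\eps^{2}W$, gives
\begin{equation}
\int_{S}\|\ee^{-\ii tM}\psi_{t}-\tilde{\psi}_{t}\|^{2}dk\leq C|t|(EW-M)+C_{M}\eps^{2}. \label{tilde}
\end{equation}

Fix a unit vector $\theta$ and $\mu>0$. For $\im z\leq0$, $z\neq0$, define $\psi$ and $g_\eps$ by
\begin{equation}
(\eps^{2}\mu+\ii\theta\cdot D+\ii zL)\psi=\eps^{2},\qquad g_{\eps}(z)=E\psi. \label{res}
\end{equation}
The operator in (\ref{res}) is closed on the domain of $|D|^{2}$. By (\ref{pos}), both it and its adjoint have real part at least $\eps^{2}\mu$, so it is invertible. Thus $g_{\eps}$ is holomorphic in the lower half plane, continuous up to $R\setminus\{0\}$, and bounded by $1/\mu$. Pairing (\ref{res}) with $\psi$ and with $1$, we get
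\begin{gather}
\mu\|\psi\|^{2}+|\im z|\,\eps^{-2}\langle\psi,L\psi\rangle=\re g_{\eps}, \label{id1}\\
\mu g_{\eps}+\ii z\eps^{-2}\langle1,L\psi\rangle=1. \label{id2}
\end{gather}
On the boundary, with $k=r\theta$,
\begin{equation}
g_{\eps}(1/r)=\int_{0}^{\infty}\ee^{-\mu s}E\tilde{\psi}_{s/r}(k)\,ds. \label{laplace}
\end{equation}

To prove (\ref{apriori}), take $M=1$. The function $b=1-\mu\re g_{\eps}$ is bounded, harmonic and nonnegative. At $z=-\ii$, (\ref{id1}) and $\|\psi\|\geq\re g_{\eps}$ give $\eps^{-2}\langle\psi,L\psi\rangle\leq b/\mu$. Also $\langle1,L1\rangle=\eps^{2}EW$. By (\ref{id2}) and the Cauchy--Schwarz inequality for the positive form $L$, we have $b^{2}\leq b\,EW/\mu$. Poisson's formula then yields
\[
\frac{1}{\pi}\int\frac{b(x)}{1+x^{2}}\,dx=b(-\ii)\leq\frac{EW}{\mu}.
\]
Let $m_{k}$ be the spectral measure of $\eps^{-2}(k\cdot D+L)$ at the vector $1$. With $\mu=1/|t|$ and $k\in S$,
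\[
\|\tilde{\psi}_{t}(k)-1\|^{2}=\int|\ee^{-\ii t\nu}-1|^{2}m_{k}(d\nu)\leq C\int\frac{\nu^{2}\,m_{k}(d\nu)}{r^{2}\mu^{2}+\nu^{2}}=Cb(1/r).
\]
We integrate over $r$ and $\theta$ and use (\ref{tilde}). This proves (\ref{apriori}) for $|t|\geq\eps^{2}$. For $|t|\leq\eps^{2}$ it follows from $\|\psi_{t}-1\|\leq C|t|/\eps$.

To prove (\ref{weak}), fix $M$ and $z$ with $\im z<0$. By (\ref{id1}) and (\ref{pos}), the variables $\psi$, $\eps^{-1}D\psi$ and $W^{1/2}\psi$ are bounded in $L_{2}$. Along a subsequence $\psi$ converges weakly, and by ergodicity its limit is a constant $c$. Since $W^{1/2}$ converges strongly, $W^{1/2}\psi$ converges weakly to $c\lim W^{1/2}$. Hence $E(W\psi)\to cw$.

Put $\ell(\xi)=\theta\cdot\xi+z|\xi|^{2}/2$ and take a real $\chi\in C_{c}^{\infty}(R^{d}\setminus\{0\})$. The variable $V'=(\chi/\bar{\ell})(D)V$ is bounded. Pairing (\ref{res}) with it, we find
\[
\eps^{-1}\langle\chi(D)V,\psi\rangle=-z\langle V',V\psi\rangle+O(\eps)\to-zc\int\frac{\chi f}{\ell}\,d\xi.
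\]
The remaining part satisfies
\[
\eps^{-1}|\langle(1-\chi(D))V,\psi\rangle|\leq C\Big(\int(1-\chi)^{2}f|\xi|^{-2}d\xi\Big)^{1/2}.
\]
Letting $\chi\uparrow1$, we obtain $\eps^{-1}E(V\psi)\to-zc\int f/\ell$. Now (\ref{id2}) determines $c$, and
\[
g_{\eps}(z)\to(\mu+\Phi_{\theta}(z)+\ii zw)^{-1}.
\]
The Poisson kernels span a dense subspace of $L_{1}(R)$, so the boundary values converge weak$^{\ast}$. By (\ref{laplace}) and the uniqueness of Laplace transforms, $E\tilde{\psi}_{t}(k)$ converges to $\ee^{-t(\Sigma(k)+\ii w)}$ weak$^{\ast}$ in $L_{\infty}((0,\infty)\times S)$.

Since $|E\tilde{\psi}_{t}-E\tilde{\psi}_{s}|\leq\|\tilde{\psi}_{t-s}-1\|$, the preceding estimate, which holds for each $M$, makes the maps $t\mapsto E\tilde{\psi}_{t}\in L_{2}(S)$ equicontinuous. So the weak convergence holds for each fixed $t$. Finally we apply (\ref{tilde}) and let $M\to\infty$. \ $\square$

\bigskip

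The bound (\ref{apriori}) also expresses the finite speed of the wave. For $k\in S$ we have $|\xi|\leq C(1+|\Lambda_{k}(\xi)|)$, so (\ref{energy}) gives $\|D\psi_{s}\|\leq C(\|\psi_{s}-1\|+\eps)$. By Duhamel's formula, $\eps^{2}\|\nabla_{k}\psi_{t}\|\leq|\int_{0}^{t}\|D\psi_{s}\|ds|$. Hence
\begin{equation}
\eps^{2}\Big(\int_{S}\|\nabla_{k}\psi_{t}\|^{2}dk\Big)^{1/2}\leq C|t|(|t|^{1/2}+\eps). \label{speed}
\end{equation}

We can now state the main theorem. For $a\in L_{2}(R^{d})$ define the wave packet
\[
a_{k}(x)=\eps^{d}a(\eps^{2}x)\ee^{\ii k\cdot x}.
\]
For a Schwartz function $G(x,k)=\int\ee^{\ii\kappa\cdot x}G_{\kappa}(k)d\kappa$ on phase space, put $G(\eps^{2}x,\pp)=\int\ee^{\ii\eps^{2}\kappa\cdot x}G_{\kappa}(\pp)d\kappa$.

\begin{theorem}
\label{main}Assume that $V$ is bounded, satisfies (A), and has a bounded spectral density. If $d=2$, assume also (\ref{IR}). Let $a\in L_{2}(R^{d})$ have norm one, let $t\geq0$, and put $\Psi_{k}=\ee^{-\ii tH/\eps^{2}}a_{k}$. Then, as $\eps\to0$,
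\begin{equation}
\langle\ee^{-\ii tH_{0}/\eps^{2}}a_{k},\Psi_{k}\rangle\to\ee^{-t\Sigma(k)}, \label{R1}
\end{equation}
and, for every Schwartz function $G$,
\begin{equation}
\langle\Psi_{k},G(\eps^{2}x,\pp)\Psi_{k}\rangle\to\int|a(x)|^{2}\,E_{k}G\Big(x+\int_{0}^{t}K_{s}ds,\,K_{t}\Big)dx. \label{R2}
\end{equation}
Both limits hold in $L_{2}(\Omega\times\{|k|\leq r\})$ for every finite $r$.
\end{theorem}

\begin{remark}
The Weyl quantization of $G$ differs from ours by $O(\eps^2)$ in norm. So (\ref{R2}) says that the rescaled Wigner function converges weakly to the solution of (\ref{Boltz}) with initial value $|a(x)|^{2}dx\otimes\delta_{k}$, without taking the expectation over the medium. The random origin is immaterial: a translation by $y\in[0,1)^{d}$ changes $a_{k}$ only by a phase and an error $o(1)$.
\end{remark}

\begin{remark}
Theorem \ref{main} does not contain the results quoted in the introduction, which for special potentials treat a fixed initial state or longer times. We do not know whether it extends to unbounded spectral densities, or to all regular fields with a commuting filtration.
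\end{remark}

\textbf{Proof of Theorem \ref{main}.} We pass to a limit algebra, in which the linear term of (\ref{U}) becomes an explicit operator on a space of paths. We compute the projection of $U_{t}$ on this term, and deduce that $U_{t}$ equals an explicit function on paths. Both assertions will be read from this function.

\bigskip

\textbf{The central limit theorem for the linear term}

\bigskip

By a \textit{weight} we mean a bounded measurable function $h(s,\xi)$ which vanishes for large $|s|$. Put $\hat{h}(\nu,\xi)=\int h(s,\xi)\ee^{\ii s\nu}ds$ and
\[
X_{Z}(h)=\eps^{-1}\int\alpha_{s}(h(s,D)Z)\,ds.
\]
The symbol of $X_{Z}(h)q$ is $\eps^{-1}\hat{h}(\Lambda_{k}(D)/\eps^{2},D)Z$. It follows that
\begin{equation}
\beta_{\kappa}X_{Z}(h)=X_{Z}(h\ee^{\ii s\kappa\cdot\xi}). \label{beta}
\end{equation}
Parseval's identity in the component of $k$ along $\xi$ gives
\begin{equation}
\|X_{Z}(h)q\|_{2}^{2}\leq C\iint|h(s,\xi)|^{2}f_{Z}(\xi)|\xi|^{-1}ds\,d\xi. \label{parseval}
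\end{equation}

Let $\mathcal{P}_{n}$ be the set of paths $(k_{0},s_{1},k_{1},\dots,s_{n},k_{n})$, with arbitrary real times $s_j$ and the measure $1_{S}(k_{0})dk_{0}\prod_{j}ds_{j}\,\sigma(k_{j-1},dk_{j})$. Put $\mathcal{F}=\bigoplus_{n\geq0}L_{2}(\mathcal{P}_{n})$, and let $\mathbf{1}$ be the constant function on $\mathcal{P}_{0}=S$.

A function $\phi$ on $S$ acts on $\mathcal{F}$ by multiplication by its value at the last momentum. A weight acts by the sum of a creation and an annihilation operator:
\begin{align*}
(x(h)F)(k_{0},\dots,k_{n})={}&h(s_{n},k_{n}-k_{n-1})F(k_{0},\dots,k_{n-1})\\
&+\iint h(s,k_{n}-k')F(k_{0},\dots,k_{n},s,k')\,ds\,\sigma(k_{n},dk').
\end{align*}
The first term is absent for $n=0$. We define $x_{Z}(h)$ in the same way, using the kernel $\sigma_{Z}$ built from $f_{Z}$. By the Cauchy--Schwarz inequality,
\begin{equation}
\|x_{Z}(h)\|_{\infty}^{2}\leq4\sup_{k\in S,\,\pm}\iint|h(s,\pm(k'-k))|^{2}ds\,\sigma_{Z}(k,dk'). \label{norm}
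\end{equation}
Since $d\geq2$, for $0\leq\gamma<1$ we have
\begin{equation}
\sup_{k\in S}\int|k'-k|^{-\gamma}\sigma_{Z}(k,dk')\leq C_{\gamma}\sup f_{Z}. \label{sing}
\end{equation}

Fix a sequence $\eps\to0$ and a free ultrafilter on it. It suffices to prove the theorem along the ultrafilter. Let $\mathcal{N}$ be the tracial ultraproduct of the finite algebra $q\mathcal{M}q$. It consists of the sequences bounded in norm, modulo those which tend to zero in $\|\cdot\|_{2}$. It is a finite von Neumann algebra with the limit trace (Sinclair and Smith, 2008, Appendix A). A sequence bounded in every $\|\cdot\|_{r}$, $r<\infty$, defines an element of every $L_{r}(\mathcal{N})$, by truncation of its singular values.

Let $Z$ be elementary and let the weights be smooth. By Lemma \ref{moments}, the operators $qX_{Z}(h)q$ and the continuous functions $\phi$ have, in the limit, the joint moments of $x_{Z}(h)$ and $\phi$ at the vector $\mathbf{1}$. Thus $qX_{Z}(h)q$ defines an element of $\mathcal{N}$ which obeys (\ref{norm}).

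Now take the elementary fields $Z_{j}$ of Lemma \ref{approx}. By (\ref{parseval}), $qX_{Z_{j}}(h)q$ converges to $qX_{V}(h)q$ in $\|\cdot\|_{2}$, uniformly in $\eps$. The densities $f_{Z_{j}}$ are uniformly bounded and converge to $f$ in $L_{1}(d\xi/|\xi|)$, so $dk\,\sigma_{Z_{j}}\to dk\,\sigma$ in total variation over $S$. Hence $qX_{V}(h)q$ defines an element of $\mathcal{N}$, and these elements have the joint moments of the $x(h)$. We denote them by $x(h)$ as well. Bounded approximation in $L_{2}$ extends this to measurable $\phi$ and to $x_{t}:=x(1_{[0,t]})$.

Let $\mathcal{N}_{0}$ be the von Neumann subalgebra generated by the $\phi$ and the $x(h)$, and let $\mathcal{E}$ be the trace preserving conditional expectation onto it. The map $A\mapsto A\mathbf{1}$ is an isometry of $L_{2}(\mathcal{N}_{0})$ into $\mathcal{F}$. It is onto by Lemma \ref{wick}, and we identify the two spaces.

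The maps $\alpha_{s}$ and $A\mapsto q\beta_{\kappa}(A)q$ induce automorphisms of $\mathcal{N}$, because $\|\beta_{\kappa}q-q\|_{2}\to0$. They preserve $\mathcal{N}_{0}$, so they commute with $\mathcal{E}$. On $\mathcal{F}$, $\alpha_{s}$ translates all times by $s$. By (\ref{beta}), $\beta_{\kappa}$ is multiplication by $\ee^{\ii\kappa\cdot\zeta}$, where
\[
\zeta=\sum_{j=1}^{n}s_{j}(k_{j}-k_{j-1}).
\]

By (\ref{energy}), $\|(1-q)U_{t}q\|_{2}\to0$. So $qU_{t}q$ defines a unitary element of $\mathcal{N}$, still denoted by $U_{t}$, and $U_{s+t}=\alpha_{s}(U_{t})U_{s}$. At this point we do not know that $U_{t}\in\mathcal{N}_{0}$.

\bigskip

\textbf{Projection on the linear term}

\begin{proposition}
\label{first}In $\mathcal{N}$ we have $|\tau((U_{t}-1+\ii x_{t})x_{t})|\leq Ct^{13/12}$ for $0<t\leq1$.
\end{proposition}

Proof. We work first with $\eps>0$ small. Fix an elementary $Z$ with $f_{Z}\leq5\sup f$. Fix also smooth functions $h(s)$ and $\chi(k)$ with values in $[0,1]$, supported in $[-1,2]$ and in the interior of $S$ respectively.

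For $I=[s,s+\delta]$ put $B_{I}=\alpha_{s}(U_{\delta})-1$. If $I'$ and $I''$ are the left and right halves of $I$, then $B_{I}=B_{I'}+B_{I''}+B_{I''}B_{I'}$. Let $\mathcal{D}_{j}$ be the partition of $[0,t]$ into $2^{j}$ equal intervals, and choose $j_{0}$ with $\eps^{3}\leq2^{-j_{0}}t<2\eps^{3}$. Then
\begin{equation}
U_{t}-1=\sum_{I\in\mathcal{D}_{j_{0}}}B_{I}+\sum_{j<j_{0}}\sum_{I\in\mathcal{D}_{j}}B_{I''}B_{I'}. \label{dyadic}
\end{equation}
By (\ref{U}), each term of the first sum equals $-\ii X_{V}(1_{I})+O(\eps^{4})$ in operator norm. So this sum is $-\ii X_{V}(1_{[0,t]})+O(\eps)$.

Consider a term of the second sum. Let $I$ have midpoint $s_{0}$ and length $2\delta$, so that $\delta\geq\eps^{3}$. Applying $\alpha_{-s_{0}}$, we get
\[
\tau(\chi B_{I''}B_{I'}\chi X_{Z}(h))=\tau(AY),
\]
where
\[
Y=X_{Z}(h(\cdot+s_{0})),\qquad A=Q_{-\delta}^{\ast}Q_{\delta},\qquad Q_{t}=(U_{-t}^{\ast}-1)\chi.
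\]
The symbol of $Q_{t}$ is $\chi(\psi_{t}-1)$. By (\ref{apriori}) and (\ref{speed}),
\begin{gather*}
\|Q_{\pm\delta}\|_{2}\leq C\delta^{1/2},\\
\|\beta_{\kappa}Q_{\pm\delta}-Q_{\pm\delta}\|_{2}\leq|\kappa|\big(C\delta(\delta^{1/2}+\eps)+C_{\chi}\eps^{2}\delta^{1/2}\big).
\end{gather*}
Let $\rho$ be a smooth even probability density on the unit ball. Put $\eta=\delta^{1/2}$ and $\Pi=\int\rho(\kappa)\beta_{\kappa/\eta}\,d\kappa$. Since $\eps\leq\delta^{1/3}$, we obtain
\begin{equation}
\|A\|_{1}\leq C\delta,\qquad\|A-\Pi A\|_{1}\leq(C+C_{\chi}\eps^{2}\delta^{-2/3})\delta^{7/6}, \label{A}
\end{equation}
where $\eps^{2}\delta^{-2/3}\leq1$. The momenta are shifted by at most $\eps^2/\eta\leq\eps^{1/2}$, so $\Pi A\in q\mathcal{M}q$ for small $\eps$. Write $\tau(AY)=\tau((A-\Pi A)Y)+\tau(A\,\Pi Y)$. Since $\|A\|_{\infty}\leq4$, H\"{o}lder's inequality gives
\begin{equation}
|\tau(AY)|\leq C\|A-\Pi A\|_{1}^{13/14}\|qYq\|_{14}+C\|A\|_{1}^{13/14}\|q(\Pi Y)q\|_{14}. \label{holder}
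\end{equation}

By (\ref{beta}), $\Pi Y=X_{Z}(h')$ with $h'(s,\xi)=h(s+s_{0})\hat{\rho}(s\xi/\eta)$. We estimate it in two ways. The frequencies of $Z$ lie in a compact set away from zero. So Lemma \ref{moments}(i) gives, uniformly in $\eps$ and $I$,
\[
\|qYq\|_{14}\leq C_{Z,h},\qquad\|q(\Pi Y)q\|_{14}\leq C_{Z,h}\eta^{1/2}.
\]
Also $\int|h'(s,\xi)|^{2}ds\leq C\min(1,\eta/|\xi|)\leq C(\eta/|\xi|)^{2/3}$. For fixed $I$, it follows from (\ref{norm}) and (\ref{sing}) that the limits of these two norms are at most $C$ and $C\eta^{1/3}$, with $C$ independent of $Z$ and $h$.

Note that $\frac76\cdot\frac{13}{14}=\frac{13}{12}$ and $\frac{13}{14}+\frac16>\frac{13}{12}$. So (\ref{A}) and (\ref{holder}) give $|\tau(AY)|\leq C_{Z,h,\chi}\delta^{13/12}$ uniformly, and $\lim|\tau(AY)|\leq C\delta^{13/12}$ for each $I$. The first bound allows us to pass to the limit term by term in (\ref{dyadic}). The second then gives
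\[
\lim|\tau(\chi(U_{t}-1+\ii X_{V}(1_{[0,t]}))\chi X_{Z}(h))|\leq C\sum_{j\geq0}2^{j}(2^{-j}t)^{13/12}\leq Ct^{13/12},
\]
with $C$ independent of $Z$, $h$ and $\chi$. We conclude by letting $Z\to V$, $h\to1_{[0,t]}$ and $\chi\to1_{S}$. \ $\square$

\bigskip

\textbf{Identification of the evolution}

\bigskip

Define $u_{t}\in\mathcal{F}$ by giving it, on $\mathcal{P}_{n}$, the value
\[
u_{t}=(-\ii)^{n}1_{\{0<s_{1}<\dots<s_{n}<t\}}\exp\Big(-\sum_{j=0}^{n}(s_{j+1}-s_{j})\Sigma(k_{j})\Big),
\]
where $s_{0}=0$ and $s_{n+1}=t$. Since $2\re\Sigma=\Gamma$, the function $|u_{t}|^{2}$ is the density of the path of $K$ on $[0,t]$, given $K_{0}=k_{0}$. In particular $\|u_{t}\|_{2}^{2}=|S|=\|U_{t}\|_{2}^{2}$.

By Lemma \ref{wick}, there is $t_{0}\in(0,1]$ such that, for $t\leq t_{0}$, the components of $u_{t}$ form a norm convergent series in $\mathcal{N}_{0}$, and $u_{s+t}=\alpha_{s}(u_{t})u_{s}$ for all $s\geq0$.

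\begin{proposition}
\label{ident}We have $U_{t}=u_{t}$ for all $t\geq0$.
\end{proposition}

Proof. By the two product formulas, it is enough to treat $t\leq t_{0}$. Put $R_{t}=U_{t}-u_{t}$ and $e_{t}=\mathcal{E}R_{t}$. By (\ref{weak}), $e_{t}$ has no component on $\mathcal{P}_{0}$. The equality of the norms of $U_{t}$ and $u_{t}$ means that
\begin{equation}
\|R_{t}\|_{2}^{2}=-2\re\langle u_{t},e_{t}\rangle. \label{pyth}
\end{equation}

\textit{Step 1: a gain of regularity.} For $\re z\geq0$ we have $\min(1,|z|^{2})\leq C\int_{0}^{1}(1-\re\ee^{-sz})ds$. So Theorem \ref{golden} gives $\int_{S}\min(1,t^{2}|\Sigma|^{2})dk\leq Ct$. It follows that
\[
u_{t}=\ee^{-t\Sigma}-\ii x_{t}+r_{t},\qquad\|r_{t}\|_{2}\leq Ct.
\]
Since $\|x_{t}\|_{2}\leq Ct^{1/2}$, Proposition \ref{first} implies $|\langle x_{t},e_{t}\rangle|\leq Ct^{13/12}$. By (\ref{pyth}), $\|R_{t}\|_{2}^{2}\leq Ct^{13/12}+Ct\|R_{t}\|_{2}$. Therefore
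\begin{equation}
\|e_{t}\|_{2}\leq\|R_{t}\|_{2}\leq Ct^{13/24}. \label{gain}
\end{equation}

\textit{Step 2: the error has short range.} By (\ref{speed}), $\|\beta_{\kappa}U_{t}-U_{t}\|_{2}\leq C|\kappa|t^{3/2}$ in $\mathcal{N}$. Apply $\mathcal{E}$, let $\kappa\to0$ and use Fatou's lemma. This gives $\|\,|\zeta|\mathcal{E}U_{t}\|_{2}\leq Ct^{3/2}$. The same bound holds for $u_{t}$, because $|\zeta|\leq Cnt$ on its support in $\mathcal{P}_{n}$. Interpolating with (\ref{gain}), we obtain for $\gamma=0.49$
\[
\|\,|\zeta|^{\gamma}e_{t}\|_{2}\leq Ct^{13(1-\gamma)/24+3\gamma/2}\leq Ct^{1.01}.
\]
Let $F$ be a bounded function on $\mathcal{P}_{n}$, $n\geq1$, supported on bounded times. Then $\|\,|\zeta|^{-\gamma}\alpha_{-s}F\|_{2}\leq C_{F}$ for $0\leq s\leq1$. Indeed, the integral of $|\zeta|^{-2\gamma}$ over a bounded range of $s_{1}$ is at most $C|k_{1}-k_{0}|^{-2\gamma}$, and (\ref{sing}) applies because $2\gamma<1$. Hence, with pointwise absolute values on paths,
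\begin{equation}
\langle|F|,|\alpha_{s}e_{t}|\rangle\leq C_{F}\,t^{1.01}. \label{short}
\end{equation}

\textit{Step 3: the error vanishes.} The function $\Theta=\im\Sigma$ may be unbounded, so we first remove it. For $I=[s,s+\delta]$, with $A$ standing for any of $U,u,R,e$, put
\[
A_{I}=\ee^{\ii(s+\delta)\Theta}\alpha_{s}(A_{\delta})\ee^{-\ii s\Theta}.
\]
The two outer factors are unitaries of $\mathcal{N}_0$, and they multiply functions on paths by a phase. We have $U_{I}=U_{I''}U_{I'}$ and $u_{I}=u_{I''}u_{I'}$. The component of $u_{I}$ on $\mathcal{P}_{0}$ is $\ee^{-\delta\Gamma/2}$. So Lemma \ref{wick} gives $\|u_{I}-1\|_{\infty}\leq C\delta^{1/2}$.

Let $m(\delta)=\|e_{\delta}\|_{1}=\|e_{I}\|_{1}$, the norm being that of $L_1(\mathcal{N}_0)$. Since $\tau(e_{I})=0$, identity (\ref{pyth}) yields
\begin{equation}
\|R_{I}\|_{2}^{2}=-2\re\tau((u_{I}-1)^{\ast}e_{I})\leq C\delta^{1/2}m(\delta). \label{quad}
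\end{equation}
The product formulas give
\[
e_{I}-e_{I'}-e_{I''}=e_{I''}(u_{I'}-1)+(u_{I''}-1)e_{I'}+\mathcal{E}(R_{I''}R_{I'}).
\]
Thus, for an interval of length $2\delta$,
\begin{equation}
\|e_{I}-e_{I'}-e_{I''}\|_{1}\leq C\delta^{1/2}m(\delta). \label{sew}
\end{equation}
By (\ref{gain}), the right side is at most $C\delta^{25/24}$. Therefore $\sum_{I\in\mathcal{D}_{j}}e_{I}$ converges in $L_{1}(\mathcal{N}_{0})$ to an element $\Xi$, and $\|e_{[0,t]}-\Xi\|_{1}\leq Ct^{25/24}$.

By (\ref{short}), $\tau(F^{\ast}\Xi)=0$ for every $F$ as in Step 2. The same holds for bounded $F$ on $\mathcal{P}_{0}$. Every polynomial in the generators of $\mathcal{N}_{0}$ is a finite sum of such functions, and these polynomials are weak$^{\ast}$ dense. Hence $\Xi=0$ and $m(t)\leq Ct^{25/24}$ for all $t\leq t_0$.

Finally, (\ref{sew}) implies $m(2\delta)\leq(2+C\delta^{1/2})m(\delta)$. Iterating, we get $m(t)\leq C2^{j}m(2^{-j}t)$, which tends to zero as $j\to\infty$. So $m(t)=0$, and $R_{t}=0$ by (\ref{quad}). \ $\square$

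\bigskip

\textbf{Convergence for wave packets}

\bigskip

Let $A^{\eps}\in\mathcal{M}$ be bounded in norm, and suppose that $qA^{\eps}q$ defines an element $A$ of $\mathcal{N}_{0}$. Let $A^{0}(k)$ be the component of $A$ on $\mathcal{P}_{0}$; it is a bounded function. We claim that, for $a,b\in L_{2}(R^{d})$,
\begin{equation}
\langle b_{k},A^{\eps}a_{k}\rangle\to\langle b,a\rangle A^{0}(k)\quad\text{in }L_{2}(\Omega\times S). \label{packet}
\end{equation}
We may assume that $\hat{a},\hat{b}\in C_{c}^{\infty}$ and that $k$ stays away from the boundary of $S$. In terms of the symbol of $A^\eps q$,
\[
\langle b_{k},A^{\eps}a_{k}\rangle=(2\pi)^{-d}\int\hat{a}(\kappa)\,\overline{\hat{b}}(\kappa+\eps^{-2}D)A_{k+\eps^{2}\kappa}^{\eps}\,d\kappa.
\]
For $A^{\eps}=A^{0}(\pp)$, the claim follows from the continuity of translations in $L_2$. So we may assume $A^{0}=0$. It then suffices to show that $\int_{S}\|1_{\{|D|\leq C\eps^{2}\}}A_{k}^{\eps}\|^{2}dk\to0$.

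Partition $S$ into small cells $S_{i}$ with null boundaries. The last integral is at most $\sum_{i}\|1_{S_{i}}(\pp)A^{\eps}1_{S_{i}}(\pp)\|_{2}^{2}+o(1)$. The limit of this sum is the integral of $|A|^{2}$ over the paths whose two ends lie in the same cell. It tends to zero with the size of the cells, because $k_{n}\neq k_{0}$ almost everywhere when $n\geq1$. This proves (\ref{packet}).

Taking $A^{\eps}=U_{t}$, we obtain (\ref{R1}) on $S$. For (\ref{R2}) it is enough, by dominated convergence, to consider $G(x,k)=\ee^{\ii\kappa\cdot x}\phi(k)$. The left side is then $\langle b_{k},A^{\eps}a_{k}\rangle$, with $b=\ee^{-\ii\kappa\cdot x}a$ and
\[
A^{\eps}=\ee^{\ii t\eps^{2}|\kappa|^{2}/2}\,\beta_{\kappa}(U_{t})^{\ast}\,\ee^{\ii t\kappa\cdot\pp}\phi(\pp)\,U_{t}.
\]
By Proposition \ref{ident}, the limit belongs to $\mathcal{N}_{0}$. Its component $A^{0}(k)$ is the integral of $\ee^{\ii\kappa\cdot(tk_{n}-\zeta)}\phi(k_{n})|u_{t}|^{2}$ over the paths starting at $k$. Since $tk_{n}-\zeta=\sum_{j}(s_{j+1}-s_{j})k_{j}$, we get
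\[
A^{0}(k)=E_{k}\Big[\exp\Big(\ii\kappa\cdot\int_{0}^{t}K_{s}ds\Big)\phi(K_{t})\Big].
\]
Now (\ref{packet}) gives (\ref{R2}) on $S$. The shell is arbitrary and all the quantities are bounded, so the theorem follows. \ $\square$

\section{Examples}

\textbf{Functions of i.i.d.}

\bigskip

Let $\Omega_{0}$ be the canonical space of an i.i.d. field, and let $\mathcal{C}$ consist of the bounded centered functions of finitely many coordinates. Their cumulants have finite support, and $\mathcal{C}$ is dense among the centered variables. So (A) holds whenever the variables $V(y,\cdot)$ are centered. In particular we have the following statement.

\begin{corollary}
\label{alloy}Let $(X_{\mathbf{n}})_{\mathbf{n}\in Z^{d}}$ be a bounded centered Bernoulli field with a bounded spectral density $f_{X}$, extended periodically. Let $v$ be a bounded real function with compact support, and assume $\int v=0$ if $d=2$. Then Theorem \ref{main} holds for the potential $\sum_{\mathbf{n}}X_{\mathbf{n}}v(x-\mathbf{n})$, with $f=|\hat{v}|^{2}f_{X}$.
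\end{corollary}

The restrictions of a white noise or of a Poisson process to the unit cubes are i.i.d. So, for $d\geq3$, the theorem also applies to every bounded centered stationary functional of these processes which has a bounded spectral density.

\begin{example}
(Long range dependence) Let $(G_{\mathbf{n}})$ be a centered Gaussian field with an arbitrary nonzero spectral density. It is a linear function of an i.i.d. field. Let $(\eta_{\mathbf{n}})$ be i.i.d. symmetric signs, independent of it, and put
\[
X_{\mathbf{n}}=\eta_{\mathbf{n}}1_{\{G_{\mathbf{n}}>0\}}.
\]
These variables are uncorrelated, so Corollary \ref{alloy} applies. The covariances of $X_{\mathbf{n}}^{2}$, and hence the fourth cumulants of the field, can decay arbitrarily slowly.
\end{example}

\textbf{Fields of zero entropy}

\begin{example}
(Commuting automorphisms) Let $(T^{\mathbf{n}})$ be a mixing action of $Z^{d}$, $d\geq2$, by automorphisms of a finite dimensional torus. It has zero entropy. By Schmidt and Ward (1993), it is mixing of all orders.

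A joint cumulant of translates of fixed characters takes finitely many values, and it tends to zero as the diameter of the set of indices grows. So it has finite support. We may therefore take for $\mathcal{C}$ the real centered trigonometric polynomials. The conclusion of Corollary \ref{alloy} holds for $X_{\mathbf{n}}=X_{\mathbf{0}}\circ T^{\mathbf{n}}$, for every bounded centered $X_{\mathbf{0}}$ with a bounded spectral density.
\end{example}

\section{Supplementary results}

We prove here the four lemmas used above. The first shows that a perturbation of the potential can be measured in $L_{1}$.

\begin{lemma}
\label{compare}Let $V_{1},V_{2}$ be real stationary fields bounded by $B$, and put $H_{j}=H_{0}+V_{j}$. Then, for all real $s$,
\[
\|(\ee^{-\ii sH_{1}}-\ee^{-\ii sH_{2}})q\|_{2}^{2}\leq C\big(|s|\,E|V_{1}-V_{2}|+EV_{1}^{2}+EV_{2}^{2}\big),
\]
where $C$ depends only on $B$ and $S$.
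\end{lemma}

Proof. By Duhamel's formula, $\|\ee^{-H_{j}}\ee^{H_{0}}q-q\|_{2}\leq C\|V_{j}\|$. Since $\ee^{H_{0}}q$ is bounded, it suffices to estimate
\[
N(s)=\|\ee^{-(1+\ii s)H_{1}}-\ee^{-(1+\ii s)H_{2}}\|_{2}^{2}.
\]
By the Feynman--Kac formula, the kernel of $\ee^{-rH_{j}}$ is at most $\ee^{rB}$ times the heat kernel. So $\|Z\ee^{-rH_{j}}\|_{2}\leq C\|Z\|$ for $1/2\leq r\leq1$ and every bounded field $Z$. Duhamel's formula now gives $N(0)\leq C\|V_{1}-V_{2}\|^{2}$. Using the same bound twice with $Z=|V_{1}-V_{2}|^{1/2}$, we get
\[
|N'(s)|\leq2\,|\tau(\ee^{-(1-\ii s)H_{1}}(V_{1}-V_{2})\ee^{-(1+\ii s)H_{2}})|\leq CE|V_{1}-V_{2}|.\quad\square
\]

\begin{lemma}
\label{approx}Under the conditions of Theorem \ref{main}, there are elementary fields $Z_{j}$ such that $f_{Z_{j}}\leq5\sup f$ and $\|\,|D|^{-1/2}(Z_{j}-V)\|\to0$.
\end{lemma}

Proof. We may assume $b=\sup f>0$. Choose an even $\chi\in C_{c}^{\infty}(R^{d}\setminus\{0\})$, $0\leq\chi\leq1$, for which $\|\,|D|^{-1/2}(1-\chi(D))V\|$ is small. By (A), $V$ is a limit in $L_{2}$ of variables $Z$ of the form (\ref{elem}), with $v_{i}$ bounded and supported in $[0,1)^{d}$. For these $f_{Z}$ is continuous and the $\hat{v}_{i}$ are smooth.

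On the set $J=\{f_{Z}>4b\}$ we have $\|1_{J}(D)V\|\leq\frac12\|1_{J}(D)Z\|$, whence $\|1_{J}(D)Z\|\leq2\|Z-V\|$. Take a smooth even function $m$ with values in $[0,1]$ which, on the support of $\chi$, equals $1$ where $f_{Z}\leq4b$ and $0$ where $f_{Z}\geq5b$. Then $(\chi m)(D)Z$ is elementary, its spectral density is at most $5b$, and
\[
\|(\chi m)(D)Z-\chi(D)V\|\leq3\|Z-V\|.
\]
Since $|\xi|^{-1/2}$ is bounded on the support of $\chi$, the lemma follows. \ $\square$

\begin{lemma}
\label{moments}Let $Z$ be elementary. Let $h_{1},\dots,h_{n}$ be smooth weights, and let $\phi_{1},\dots,\phi_{n}$ be continuous on $S$ and zero outside. Put
\[
M_{\eps}=\tau\big(\phi_{n}X_{Z}(h_{n})\cdots\phi_{1}X_{Z}(h_{1})\big).
\]

(i) Suppose that $\eps^{2}\leq\eta\leq1$ and $|\hat{h}_{j}(\nu,\xi)|\leq\eta(1+\eta|\nu|)^{-2n}$ for $\xi$ in the supports of the $\hat{v}_{i}$. Then $|M_{\eps}|\leq C\eta^{n/2}$, with $C$ independent of $\eps$, $\eta$ and the weights.

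(ii) For fixed weights, $M_{\eps}\to\langle\mathbf{1},\phi_{n}x_{Z}(h_{n})\cdots\phi_{1}x_{Z}(h_{1})\mathbf{1}\rangle$ as $\eps\to0$.
\end{lemma}

Proof. Write $E\prod_{j}Z(x_{j})=\int\exp(\ii\sum_j x_{j}\cdot\xi_{j})\,\mathsf{M}(d\xi)$. We expand in cumulants for fixed $y$, apply Poisson summation, and average over $y$. This shows that $\mathsf{M}$ is a finite sum of measures with continuous compactly supported densities on affine spaces
\begin{equation}
\sum_{j\in B}\xi_{j}=\gamma_{B},\qquad B\in\pi. \label{kirch}
\end{equation}
Here $\pi$ is a partition of $\{1,\dots,n\}$ without singletons, $\gamma_{B}\in2\pi Z^{d}$, and $\sum_{B}\gamma_{B}=0$. Each density is a product over the blocks, and a pair with $\gamma_{B}=0$ contributes $f_{Z}$. With $k_{j}=k_{j-1}+\xi_{j}$, so that $k_{n}=k_{0}$,
\[
M_{\eps}=\iint\prod_{j=1}^{n}\phi_{j}(k_{j})\,\eps^{-1}\hat{h}_{j}\Big(\frac{|k_{j}|^{2}-|k_{j-1}|^{2}}{2\eps^{2}},\xi_{j}\Big)\,\mathsf{M}(d\xi)\,dk_{0}.
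\]

Fix one term. Form the connected graph whose vertices are the blocks, and in which the edge $k_{j}$ joins the block of $j$ to that of $j+1$, cyclically. Choose a spanning tree, and call the other $n-|\pi|+1$ edges free. Equations (\ref{kirch}) are Kirchhoff's rules. So the free momenta are coordinates on the space of integration, and each remaining momentum has the form
\begin{equation}
\gamma+\sum_{e\text{ free}}c_{e}k_{e},\qquad c_{e}\in\{0,1,-1\},\qquad\sum c_{e}=1, \label{tree}
\end{equation}
with a constant vector $\gamma$. The last equality holds because adding the same vector to all the $k_j$ preserves (\ref{kirch}).

Fix a free edge $e_{0}$ and put $\nu_{e}=(|k_{e}|^{2}-|k_{e_{0}}|^{2})/2\eps^{2}$. Under the assumption of (i), the integrand is at most $C(\eta/\eps)^{n}\prod(1+\eta|\nu_{e}|)^{-2}$, the product being over the other free edges. Each of them contributes at most $C\eps^{2}/\eta$ upon integration over $S$. So the term is bounded by
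\[
C\eta^{n/2}(\eps^{2}/\eta)^{n/2-|\pi|}.
\]
Since $|\pi|\leq n/2$, this proves (i). With $\eta=1$, it also shows that only pairings contribute to (ii).

For a pairing, use as variables $k_{e_{0}}$, the $\nu_{e}$, and the directions of the other free momenta. Dominated convergence applies. In the limit all free momenta lie on one sphere, and the integrand tends to zero unless every vector (\ref{tree}) lies on that sphere too. For $w\neq0$ and $d\geq2$, the equation $|w\pm k_{e}|=|k_{e}|$ holds only for a null set of directions of $k_e$. So the term vanishes in the limit unless each vector (\ref{tree}) is identically one of the free momenta.

In the remaining case, $k_{0},\dots,k_{n}$ is a closed walk which visits $n/2+1$ independent variables. By (\ref{kirch}), all $\gamma_{B}$ vanish and paired steps are opposite. So the walk uses at most $n/2$ distinct edges between these variables. They must form a tree, each edge of which is traversed twice. Hence $\pi$ is noncrossing. Conversely, every noncrossing pairing with all $\gamma_{B}=0$ is of this type.

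For such a pairing, a pair $j<l$ leads from a momentum $k$ to a new momentum $k'$ and back. By Parseval's identity its limiting contribution is
\[
\int h_{j}(s,k'-k)h_{l}(s,k-k')\,ds\;\sigma_{Z}(k,dk').
\]
The sum over noncrossing pairings is exactly the expansion of the right side of (ii) in creation and annihilation operators. \ $\square$

\bigskip

The last lemma is an operator valued form of a standard inequality for free Wick products; see Biane and Speicher (1998).

\begin{lemma}
\label{wick}Let $F$ be a bounded function on $\mathcal{P}_{n}$, supported on paths whose times lie in a bounded interval $I$. There is an operator in $\mathcal{N}_{0}$ which maps $\mathbf{1}$ to $F$, with norm at most
\[
(n+1)\,\big(|I|\sup\nolimits_{S}\Gamma\big)^{n/2}\sup|F|.
\]
On vectors supported on paths with no time in $I$, it acts by appending $n$ steps with the weight $F$.
\end{lemma}

Proof. Suppose first that $F=\phi_{0}(k_{0})\prod_{j}h_{j}(s_{j})\phi_{j}(k_{j})$. In the product $\phi_{n}x(h_{n})\cdots\phi_{1}x(h_{1})\phi_{0}$, keep the $n+1$ terms in which, for some $0\leq m\leq n$, the first $m$ operators to act are annihilations and the others are creations. Their sum maps $\mathbf{1}$ to $F$. A creation followed by a function $\phi$ and an annihilation is multiplication by a bounded function of the last momentum. So, by induction on $n$, this sum is a polynomial in the generators.

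The term with index $m$ erases the last $m$ steps of a path and appends $n-m$ new ones. When the retained part of the path is fixed, it is an integral operator with kernel $F$, between spaces of total mass at most $(|I|\sup\Gamma)^{m}$ and $(|I|\sup\Gamma)^{n-m}$. Its norm is at most its Hilbert--Schmidt norm. This gives the stated bound for all linear combinations of product functions.

A general $F$ is a limit in $L_{2}$ of such combinations, with the same bound and times in $I$. The corresponding operators are bounded in norm and converge in $L_2(\mathcal{N}_0)$, hence strongly. Finally, on vectors with no time in $I$, the terms with $m\geq1$ vanish. \ $\square$

\end{document}
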